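\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathcal{P}}
\def\M{\mathcal{M}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1}.}{\hfill $\square$\par\medskip}

\title[Andrews--Curtis moves and equations over groups]{On the Andrews--Curtis problem for equations over groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the relative Andrews--Curtis conjecture, using two one-relator
products of binary icosahedral groups. By adjoining solutions of singular
equations to a torsion-free group, we also obtain counterexamples that are
torsion-free and hyperbolic. These disprove the generalised Andrews--Curtis
conjecture in the sense of Borovik, Lubotzky and Myasnikov as well.
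\end{abstract}

\maketitle

\section{Introduction}

A finite {\em system of equations} over a group $G$ is recorded by a
{\em relative presentation}
$$\P=\<G,x_1,\dots,x_j\mid r_1,\dots,r_n\>,$$
where the $r_i$ lie in $G*F$ and $F$ is free on the unknowns $x_1,\dots,x_j$.
We call $k=n-j$ the {\em excess} of $\P$, and say that $\P$ is {\em trivial}
if the $r_i$ normally generate $G*F$. Thus a trivial presentation without
unknowns is a $k$-tuple of normal generators of $G$. If $G\ne1$ then a trivial
presentation has positive excess, because non-singular systems are always
soluble \cite{OAI}.

The following moves preserve both triviality and excess.
\begin{itemize}
\item[(M1)] Permute the relators, or replace some $r_i$ by $r_i^{-1}$, by
$r_ir_l$ with $l\ne i$, or by a conjugate in $G*F$.
\item[(M2)] Apply to all the relators an automorphism of $G*F$ that fixes $G$
pointwise.
\item[(M3)] Adjoin a new unknown $x$ and the relator $x$, or do the reverse.
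\end{itemize}
Presentations are {\em AC-equivalent} if they are joined by moves (M1), and
{\em stably equivalent} if they are joined by moves of all three types. The
conjecture of Andrews and Curtis \cite{AC} concerns the case $G=1$, $k=0$. It
has two well-known extensions in which $G$ is non-trivial.

The first is algebraic. Suppose that $G$ is finite and can be normally
generated by $k\ge2$ elements. Borovik, Lubotzky and Myasnikov \cite{BLM}
proved that two $k$-tuples of normal generators of $G$ are AC-equivalent
whenever their images in $G/[G,G]$ are. The same assertion for all finitely
generated groups is the {\em generalised Andrews--Curtis conjecture} in their
sense. Guyot \cite{Guy} proved it for soluble groups. For a perfect group it
predicts a single class.

The second is topological. Let $X$ and $X'$ be finite $2$-complexes that are
simple homotopy equivalent relative to a common subcomplex $K$. The
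{\em relative Andrews--Curtis conjecture} (see \cite[Chapter I]{HM}) asserts
that $X$ {\em $3$-deforms} to $X'$ relative to $K$. This means that they are
joined by expansions and collapses of cells outside $K$ of dimension at
most~$3$. Barmak \cite{Bar} has found presentations of the same simple homotopy
type which are inequivalent if new generators are forbidden. A counterexample
to the relative conjecture, however, must withstand (M3).

We know of no earlier counterexample to either conjecture. Our first theorem
distinguishes two explicit one-relator products.

\begin{thm}\label{finite}
Let $I$ be the binary icosahedral group, and let $a,b\in I$ have orders $4$
and $3$ respectively. Let $a',b'$ be the corresponding elements of a second
copy $I'$, and put $G=I*I'$. Then
$$\<G\mid ab'\>\quad\text{and}\quad\<G\mid ba'\>$$
are trivial presentations, and they are not stably equivalent.
\end{thm}

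These relators kill $G$ because of torsion. By contrast, Chen and Lodha
\cite{CL} have shown that a free product of two non-trivial left-orderable
groups is never the normal closure of one element. Nevertheless torsion is not
needed to distinguish normal generators, as our principal result shows.

\begin{thm}\label{main}
Let $A$ be a finitely presented torsion-free group, and let $k,N\ge1$. Then
$A$ embeds in a finitely presented, torsion-free, perfect group $G$ such that:
\begin{itemize}
\item[(i)] $G$ is the normal closure of one element;
\item[(ii)] $G$ has $N$ normally generating $k$-tuples, no two of which are
stably equivalent.
\end{itemize}
If $A$ is hyperbolic then so is $G$. If $A=1$ then $G$ is the fundamental group
of a finite aspherical $2$-complex.
\end{thm}

The first consequence is that the theorem of \cite{BLM} does not extend to
hyperbolic groups, however large $k$ is compared with the least number of
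normal generators.

\begin{cor}\label{c1}
For all $k\ge2$ and $N\ge1$ there is a torsion-free, perfect, hyperbolic group
which is the normal closure of one element, and whose normally generating
$k$-tuples fall into at least $N$ AC-equivalence classes.
\end{cor}

The second is that the relative conjecture fails, even if $K$ is aspherical
and its complement is a single cell.

\begin{cor}\label{c2}
For all $k,N\ge1$ there are a finite aspherical $2$-complex $K$ and simply
connected complexes $X_1,\dots,X_N$, each obtained from $K$ by attaching $k$
two-cells, with the following property. Any two of the $X_i$ are simple
homotopy equivalent relative to $K$, but no two are related by a
$3$-deformation relative to $K$.

For $k=1$ and $N=2$ the same conclusion, apart from asphericity, holds with $K$
any finite $2$-complex whose fundamental group is $I*I'$.
\end{cor}

Our arguments require the relations of $G$ to be held fixed. They do not decide
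the original conjecture of \cite{AC}, or the $3$-deformation problem for
$K$ a point.

The group in Theorem \ref{main} is constructed by the method that Edjvet and
Howie \cite{EH} apply to singular equations over torsion-free groups. Short
admissible cycles in the star graph are excluded, after which a weight function
and a curvature count control all pictures. In \cite{EH} the equation is
given. Here we choose the singular equations, in such a way that killing any
unknown kills the coefficient group. The idea of inserting coefficients into
the relators of a prescribed quotient is due to Rips \cite{Rips}.

To tell presentations apart we need a second ingredient, which is a version
with parameters of the degree used by Gerstenhaber and Rothaus \cite{GR}.
Its use with families of representations in $SU(2)$ was suggested by Howie's
proof of the Scott--Wiegold conjecture \cite{Ho}.

Section \ref{cors} deduces the corollaries from the theorems, and Section
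\ref{inv} introduces the invariant. Theorem \ref{finite} is then proved in
Section \ref{fin}, and Theorem \ref{main} in Section \ref{tf}. Our terminology
for pictures and star graphs is that of \cite{BP} and \cite[Section 3]{BEW}.

\section{Proof of Corollaries}\label{cors}

\begin{pfof}{Corollary \ref{c1}}
Take $A=1$ in Theorem \ref{main}, and note that AC-equivalent tuples are stably
equivalent.
\end{pfof}

\begin{pfof}{Corollary \ref{c2}}
Let $K$ be a finite connected $2$-complex with perfect fundamental group $G$.
Form $X$ and $X'$ by attaching $2$-cells along two normally generating
$k$-tuples.

Since $X'$ is simply connected, the inclusion of $K$ extends to a map
$f:X\to X'$. Since $H_1(K)=0$, the map
$$\pi_2(X')=H_2(X')\to H_2(X',K)\cong\Z^k$$
is onto. We may therefore alter $f$ on each new cell by an element of
$\pi_2(X')$, so that it induces an isomorphism $H_2(X,K)\to H_2(X',K)$. By the
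five lemma and Whitehead's theorem, $f$ is then a homotopy equivalence. It is
the identity on $K$, and it is simple because the fundamental groups are
trivial.

Now suppose that $X$ $3$-deforms to $X'$ relative to $K$. We use the standard
translation of $3$-deformations into moves on presentations (\cite{Wr}; for the
relative form see \cite{KM} and \cite[Chapter I]{HM}). According to this, the
two presentations are joined by the following operations, which leave the
generators and relators of $K$ unchanged: inverting or conjugating a relator;
multiplying a relator by another, possibly one belonging to $K$; Nielsen
transformations of the generators; and adjoining or deleting a generator $x$
together with the relator $x$. When the relators are read in $G*F$, each of
these operations has no effect or is one of (M1)--(M3). Hence the two tuples
are stably equivalent.

The first assertion now follows from Theorem \ref{main} with $A=1$, and the
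second from Theorem \ref{finite}.
\end{pfof}

\section{The Invariant}\label{inv}

Let $H\cong S^3$ be the group of unit quaternions, and put
$$C_n=\{\pm1\}^n\subset H^n,\qquad Y_n=H^n\setminus C_n.$$
Homology has coefficients in $\Lambda=\Z$ or $\Z/2$. The group $H_q(H^n)$
vanishes unless $3$ divides $q$. The group $H_q(H^n,Y_n)$ vanishes unless
$q=3n$, when it is the group $\Lambda^{C_n}$ of functions $C_n\to\Lambda$. The
exact sequence of the pair therefore gives
\begin{equation}\label{hom}
H_{3n-1}(Y_n)\cong\Lambda^{C_n}/\{\text{constants}\},\qquad H_{3n-4}(Y_n)=0.
\end{equation}
Explicitly, a $(3n-1)$-cycle in $Y_n$ bounds a chain in $H^n$, and the
corresponding function records the local degrees of this chain at the points
of $C_n$.

Fix $k\ge1$ and a closed connected manifold $S$ of dimension $3k-1$, oriented
if $\Lambda=\Z$. By a {\em family} for $G$ we mean a collection of
homomorphisms $\rho_s:G\to H$ ($s\in S$) such that $s\mapsto\rho_s(g)$ is
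continuous for each $g\in G$, and no $\rho_s$ has image in $\{\pm1\}$.

Given a family, each element of $G*F$ defines a continuous map
$S\times H^j\to H$. Its value at $(s,h_1,\dots,h_j)$ is obtained by applying
$\rho_s$ to the coefficients and substituting $h_i$ for $x_i$. So a trivial
presentation $\P$ of excess $k$ defines a map
$$r=(r_1,\dots,r_n):S\times H^j\to H^n.$$
The image of $r$ lies in $Y_n$. Indeed, a point mapped into $C_n$ would give a
homomorphism $G*F\to H/\{\pm1\}$ that kills every relator but does not kill
$G$.

Now $S\times H^j$ is a closed manifold of dimension $3k-1+3j=3n-1$. By
(\ref{hom}), the class $r_*[S\times H^j]$ is represented by a function
$d:C_n\to\Lambda$, unique up to adding a constant. Define
$$\delta(\P)=\max\{\,|d(c)-d(c')| : c,c'\in C_n\,\},$$
where the non-zero element of $\Z/2$ has absolute value $1$.

\begin{lem}\label{invariant}
For a fixed family, stably equivalent trivial presentations of excess $k$ have
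the same value of $\delta$.
\end{lem}

\begin{proof}
Permuting, inverting or multiplying relators has the effect of following $r$ by
a homeomorphism of $H^n$ that permutes $C_n$. As $H^n$ is connected, the values
of $d$ are permuted and multiplied by a common sign. So $\delta$ is unchanged.

Suppose that $r_i$ is replaced by $gr_ig^{-1}$, where $g\in G*F$. The new map
is $\kappa\circ(g,r)$, where $\kappa:H\times Y_n\to Y_n$ conjugates the $i$-th
coordinate. By the K\"unneth formula and the second part of (\ref{hom}), the
inclusion of $\{1\}\times Y_n$ in $H\times Y_n$ induces an isomorphism on
$H_{3n-1}$. Both $\kappa$ and the projection to $Y_n$ restrict to the identity
on $\{1\}\times Y_n$, so they induce the same map on $H_{3n-1}$. Hence
$r_*[S\times H^j]$ is unchanged.

An automorphism $\alpha$ as in (M2) defines a map
$$(s,h)\mapsto\big(s,\alpha(x_1)(s,h),\dots,\alpha(x_j)(s,h)\big)$$
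from $S\times H^j$ to itself. This is a homeomorphism, whose inverse is defined
in the same way by $\alpha^{-1}$. The move precedes $r$ by this homeomorphism,
and so changes $d$ at most by a sign.

Finally, (M3) replaces $r$ by $r\times\mathrm{id}_H$. Suppose that $Z$ is a
chain bounded by the cycle defined by $r$, with local degrees $d(c)$. Then
$Z\times H$ is bounded by the new cycle. Up to a common sign, its local degree
at each of $(c,1)$ and $(c,-1)$ is $d(c)$. Again $\delta$ is unchanged.
\end{proof}

\section{The Finite Factor Case}\label{fin}

Let $e_1,e_2,e_3$ be the standard imaginary quaternions. From now on we regard
$I$ as a subgroup of $H$ containing them. Recall that $I$ is perfect, and that
its only proper normal subgroups are $1$ and $\{\pm1\}$. In particular $I$ is
the normal closure of any non-central element.

\begin{pfof}{Theorem \ref{finite}}
The relation $ab'=1$ forces $a=b'=1$, because $a$ and $b'$ have coprime orders.
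It therefore kills both factors. The same applies to $ba'=1$.

Let $\Sigma\subset H$ be the $2$-sphere of pure unit quaternions. Take $k=1$,
$\Lambda=\Z/2$ and $S=\Sigma/\{\pm1\}$, a projective plane. Define a family by
$$\rho_{\pm u}(g)=g,\qquad\rho_{\pm u}(g')=ugu^{-1}\qquad(g\in I,\ u\in\Sigma).$$
The two relators give the maps
$$f_0(\pm u)=a\cdot ubu^{-1},\qquad f_1(\pm u)=b\cdot uau^{-1}$$
from $S$ to $Y_1=H\setminus\{\pm1\}$.

The element $a$ lies in $\Sigma$, while $b$ has real part $-\frac12$. Choose a
path $b_t$ in $H$ from $b$ to $-1$ along which the real part is at most
$-\frac12$. The product, in either order, of an element of $\Sigma$ and a
conjugate of $b_t$ is never $\pm1$. Replacing $b$ by $b_t$ therefore gives
homotopies in $Y_1$ from $f_0$ to a constant, and from $f_1$ to $-\varphi$,
where
$$\varphi:S\to\Sigma,\qquad\varphi(\pm u)=uau^{-1}=2(u\cdot a)u-a.$$
Here $u\cdot a$ is the Euclidean inner product.

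The only preimage of $a$ under $\varphi$ is $\pm a$, and the derivative there is
multiplication by $2$. So $\varphi$ has degree $1$ modulo $2$. Since $\Sigma$
is a deformation retract of $Y_1$, it follows that $f_{1*}[S]\ne0$, whereas
$f_{0*}[S]=0$. Thus $\delta$ takes the values $0$ and $1$ on the two
presentations, and Lemma \ref{invariant} applies.
\end{pfof}

\section{The Torsion-Free Case}\label{tf}

In this section $\Lambda=\Z$ and $S$ is the sphere of dimension $3k-1$. We first
find suitable tuples in a finitely generated group of maps $S\to H$. We then
use equations to lift them to a torsion-free group.

Let $\M$ be the group of null-homotopic continuous maps $S\to H$ under
pointwise multiplication. We identify $H$, and hence $I$, with a group of
constant maps. Call an element of $\M$ {\em axial} if it has the form
$\exp(fe)$, where $f:S\to\R$ is continuous and $e\in\{e_1,e_2,e_3\}$.

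The axial elements generate $\M$. Indeed $\M$ is path-connected in the uniform
topology, so it is generated by the maps that are uniformly close to $1$. Each
of these is a product of three axial elements, because
$$(t_1,t_2,t_3)\mapsto\exp(t_1e_1)\exp(t_2e_2)\exp(t_3e_3)$$
is a local diffeomorphism at the origin.

\begin{lem}\label{fg}
Every finite subset of $\M$ lies in a finitely generated perfect subgroup $Q$
which contains $I$, and in which the normal closure of $e_1$ is $Q$ itself.
\end{lem}

\begin{proof}
We may assume that the given elements are axial. If $\exp(fe)$ is one of them,
put $u=\exp(fe/2)$ and choose $e'\in\{e_1,e_2,e_3\}$ different from $e$.
Conjugation by $e'$ inverts $u$, so
$$\exp(fe)=(ue'u^{-1})\,e'^{-1}\in\<I,uIu^{-1}\>.$$
Let $Q$ be generated by $I$ and these finitely many groups $uIu^{-1}$. Then $Q$
is finitely generated, is perfect, and contains the given elements. The normal
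closure of $e_1$ in $Q$ contains $I$. Since $u$ commutes with $e$, the group
$uIu^{-1}$ has $e\in I$ as a non-central element. Hence the normal closure
contains $uIu^{-1}$ too.
\end{proof}

The next lemma is proved by a standard fragmentation argument.

\begin{lem}\label{frag}
If $g_1,\dots,g_k\in\M$ and the map $(g_1,\dots,g_k):S\to H^k$ has image in
$Y_k$, then $g_1,\dots,g_k$ normally generate $\M$.
\end{lem}

\begin{proof}
Let $L$ be their normal closure. Given $s_0\in S$, choose $g$ among the $g_i$
with $g(s_0)\ne\pm1$, and a pure quaternion $\xi$ that does not commute with
$g(s_0)$. Put
$$c_s(t)=\exp(t\xi)\,g(s)\exp(-t\xi)\,g(s)^{-1}.$$
The derivative of $c_{s_0}$ at $0$ is $\eta=\xi-g(s_0)\xi g(s_0)^{-1}\ne0$.
Choose $h_1,h_2,h_3\in H$ such that the $h_l\eta h_l^{-1}$ are linearly
independent, and define
$$\Psi_s(t_1,t_2,t_3)=\prod_{l=1}^3h_l\,c_s(t_l)\,h_l^{-1}.$$
Then $\Psi_s(0)=1$ for all $s$, and $\Psi_{s_0}$ has invertible derivative
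at~$0$. Apply the inverse function theorem, with $g(s)$ as a parameter. We
obtain open neighbourhoods $U$ of $s_0$ and $W$ of $1\in H$, and a continuous map
$\tau:U\times W\to\R^3$, such that
$$\Psi_s(\tau(s,y))=y,\qquad\tau(s,1)=0.$$

Suppose that $y\in\M$ takes values in $W$ and equals $1$ outside a compact
subset of $U$. Then $s\mapsto\tau(s,y(s))$ extends by zero to a continuous map
on $S$. Substituting this into $\Psi$ expresses $y$ as a product of three
conjugates of commutators of $g$ with elements of $\M$. So $y\in L$.

Cover $S$ by finitely many such sets $U$, and take a subordinate partition of
unity $\{\phi_\nu\}$. Any axial element can be written as
$$\exp(fe)=\prod_\nu\exp(\phi_\nu fe/m)^m.$$
For large $m$, each $\exp(\phi_\nu fe/m)$ lies in $L$ by the previous
paragraph. Hence $L=\M$.
\end{proof}

We turn to the equations. Consider a relative presentation over a group $B$,
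with cyclically reduced relators. Its star graph has a vertex for each unknown
and for each inverse of an unknown. It has an edge for each corner of a
relator, labelled by the coefficient at that corner. A non-empty, cyclically
reduced closed path is {\em admissible} if its label is trivial in $B$. We use
the weight test of Bogley and Pride \cite[Theorem 2.1]{BP}, together with the
consequences of asphericity collected in \cite[Sections 2 and 3]{BEW}, in the
following form.

\medskip\noindent{\bf Weight test.} {\em Suppose that every relator involves an
unknown, that none is a proper power, and that none is conjugate to another
relator or to the inverse of any relator. Suppose also that the edges of the
star graph have non-negative weights $\theta$, such that $\sum(1-\theta)\ge2$
over the corners of each relator, and every admissible path has weight at
least~$2$. Then there is no non-empty, reduced, connected spherical picture.
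Moreover $B$ embeds in the group $G$ presented, every finite subgroup of $G$ is
conjugate into $B$, and attaching the evident $1$- and $2$-cells to a $K(B,1)$
gives a $K(G,1)$.}

\begin{lem}\label{lift}
Let $P$ be a finitely presented perfect group with generators $y_1,\dots,y_m$,
and let $A$ be finitely presented and torsion-free. Put $B=A*\<z\>$, where $z$
has infinite order. Then there is a finitely presented, torsion-free, perfect
group $G$, generated by a copy of $B$ and by elements $y_1,\dots,y_m$, such
that:
\begin{itemize}
\item[(i)] the quotient of $G$ by the normal closure of $B$ is $P$, with
$y_i\mapsto y_i$;
\item[(ii)] $B$ lies in the normal closure of each $y_i$.
\end{itemize}
If $A$ is hyperbolic then so is $G$. If $A=1$ then $G$ has a finite
$2$-dimensional $K(G,1)$.
\end{lem}

\begin{proof}
We define $G$ by a relative presentation over $B$, with unknowns
$y_1,\dots,y_m$ and relators of two types. A {\em fresh} coefficient means a
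power $z^{10^p}$, where $p\ge1$ has not been used before.

For the first type, take each defining relator of $P$, append copies of
$y_1y_1^{-1}$ until its length is at least $5$, and insert a fresh coefficient
after every letter.

For the second type, fix a finite generating set of $B$ consisting of $z$ and
elements of $A$. For each $b$ in this set and each unknown $y=y_i$, impose the
singular equation
\begin{equation}\label{sing}
y\,c_1\,y\,c_2\,y\,c_3\,y^{-1}c_4\,y^{-1}c_5\,y^{-1}c_6=1,
\end{equation}
where $c_1,\dots,c_5$ are fresh and $c_6=(c_1\cdots c_5)^{-1}b$.

Killing $B$ turns the relators of the first type into those of $P$, and makes
(\ref{sing}) vacuous. This gives (i). Killing $y$ turns (\ref{sing}) into $b=1$,
which gives (ii). Abelianising (\ref{sing}) also gives $b=1$. So $G$ and $P$
have the same abelianisation, and $G$ is perfect.

Let $\nu:B\to\Z$ be the homomorphism that kills $A$ and sends $z$ to $1$. Write
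$c_\varepsilon$ for the coefficient at a corner $\varepsilon$. We claim that, for
integers $m_\varepsilon$,
\begin{equation}\label{indep}
1\le\sum_\varepsilon|m_\varepsilon|\le3\quad\Longrightarrow\quad
\sum_\varepsilon m_\varepsilon\,\nu(c_\varepsilon)\ne0.
\end{equation}
To see this, expand the second sum as $\sum_{p\ge0}\mu_p10^p$, using
$$\nu(c_6)=\nu(b)-\nu(c_1)-\dots-\nu(c_5),\qquad\nu(b)\in\{0,1\}.$$
Then $|\mu_p|\le3$ for all $p$, so the sum vanishes only if every $\mu_p$ does.
In that event $m_\varepsilon=0$ at each corner of a relator of the first type,
and the six values of $m_\varepsilon$ on any relator (\ref{sing}) are equal. As
$\sum|m_\varepsilon|\le3$, these values are zero too. This proves the claim.

By (\ref{indep}), the numbers $|\nu(c_\varepsilon)|$ are non-zero and pairwise
distinct. Hence the relators are cyclically reduced and satisfy the conditions
in the first sentence of the weight test. A cyclically reduced closed path of
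length at most $3$ cannot traverse an edge in both directions. So (\ref{indep})
also shows that every admissible path has length at least $4$.

Give each edge weight $\frac12$. Every relator has at least $5$ corners, so the
weight test applies. Thus $B$ embeds in $G$, and $G$ is torsion-free. If $A=1$
then a circle is a $K(B,1)$, and we obtain a finite $2$-dimensional $K(G,1)$.

It remains to consider hyperbolicity. Take a word that is trivial in $G$ and
has $\ell\ge1$ occurrences of unknowns. Choose a picture with this boundary
label and with the least possible number $V$ of discs. It is reduced. Every
disc is joined to the boundary, since otherwise an innermost component
containing discs would be a reduced connected spherical picture. Closed arcs
may then be discarded.

Shrinking the boundary to a point gives a connected graph on the sphere with
$V+1$ vertices and, say, $E$ edges and $\Phi$ faces. At most $\ell$ faces meet
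the new vertex. Each other face determines an admissible path, so has at least
$4$ corners. Hence $\Phi\le E/2+\ell$. Also $2E\ge5V$, so Euler's formula gives
$$1=V-E+\Phi\le V-\tfrac12E+\ell\le\ell-\tfrac14V.$$
Thus $V\le4\ell$. The relative Dehn function is therefore linear, which is to
say that $G$ is hyperbolic relative to $B$. If $A$ is hyperbolic then so is
$B$, and hence so is $G$ \cite[Corollary 2.41]{Os}.
\end{proof}

\begin{pfof}{Theorem \ref{main}}
Choose a closed coordinate ball $D\subset H^k$ that is centred at $(1,\dots,1)$
and contains no other point of $C_k$. For $q=1,\dots,N$ choose a map
$$g^{(q)}=(g^{(q)}_1,\dots,g^{(q)}_k):S\to\partial D\subset Y_k$$
of degree $q$. Its components factor through $D$, so they belong to $\M$.

By Lemma \ref{frag} we may write $e_1$, for each $q$, as a product of conjugates
in $\M$ of the $g^{(q)}_i$ and their inverses. Apply Lemma \ref{fg} to the
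finite set consisting of all the $g^{(q)}_i$ and all the conjugating elements.
We obtain a finitely generated perfect group $Q\subset\M$ that is normally
generated by $e_1$, and hence by each tuple $g^{(q)}$.

Choose a finite list of generators of $Q$ that includes $e_1$ and all the
$g^{(q)}_i$. Finitely many relations of $Q$ suffice to express each generator in
each of the following ways: as a product of commutators; as a product of
conjugates of $e_1^{\pm1}$; and, for each $q$, as a product of conjugates of the
$g^{(q)}_i$ and their inverses. Let $P$ be the group defined by these generators
and relations. It is finitely presented and perfect, and it maps onto $Q$. It is
normally generated by the generator $y_1$ corresponding to $e_1$, and by each
tuple $w^{(q)}$ of generators corresponding to $g^{(q)}$.

Let $G$ be the group given by Lemma \ref{lift}, and regard $y_1$ and the
$w^{(q)}$ as lying in $G$. Killing $y_1$, or killing the entries of any
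$w^{(q)}$, kills $B$ by part (ii) of that lemma. It then kills $G$ by part (i).
So $y_1$ normally generates $G$, and so does each $w^{(q)}$.

The composite $G\to P\to Q\subset\M$ is a family for $G$, since
$\rho_s(y_1)=e_1\ne\pm1$ for all $s$. The map $S\to Y_k$ defined by the
presentation $\<G\mid w^{(q)}\>$ is $g^{(q)}$. Its cycle is homologous to the
boundary of $q$ times $D$, a chain with local degree $q$ at $(1,\dots,1)$ and
$0$ at the other points of $C_k$. Therefore
$$\delta(\<G\mid w^{(q)}\>)=q,$$
and by Lemma \ref{invariant} no two of the $w^{(q)}$ are stably equivalent. The
other properties of $G$ are part of Lemma \ref{lift}.
\end{pfof}

\end{document}
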